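# A sharp criterion for anomalous dissipation induced by transport noise

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine which families of symmetric transport noises on the torus produce anomalous dissipation of enstrophy in the 2D Navier–Stokes equations. The criterion is an explicit integral of the noise spectrum. It holds for every noise intensity and every nonzero $L^2$ vorticity, and it gives the onset time of dissipation up to universal constants. For noise independent of the viscosity $\nu$, it covers every Kraichnan exponent $\alpha\in(0,1)$ and places the threshold at the $k^{-3}$ spectrum. For noise at frequency $M_\nu$, the threshold is $M_\nu\asymp\sqrt{\log(1/\nu)}$, which disproves a conjecture of Agresti. The criterion also holds for passive scalars in every dimension $d\ge2$. The method further gives anomalous dissipation for the SQG and porous media equations when $\alpha<1/2$.

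## 1. Introduction

### Setting

Let $d\ge 2$ and $\mathbb T^d=(\mathbb R/2\pi\mathbb Z)^d$, with normalized measure. Write $\|\cdot\|$ for the $L^2$ norm. Fix a noise intensity $\mu>0$.

Call a real sequence $(\theta_l)_{l\in\mathbb Z^d\setminus0}$ *admissible* if $\sum\theta_l^2=1$ and $\theta$ is invariant under the group $\mathcal G$ of signed permutations of coordinates. Normalized radial sequences are admissible. For one $l$ in each pair $\pm l$, fix an orthonormal basis $(e_{l,j})_j$ of $l^\perp$. Let $(\sigma_i)$ enumerate the fields
$$2\sqrt{c_d\mu}\,\theta_l\,e_{l,j}\cos(l\cdot x),\qquad 2\sqrt{c_d\mu}\,\theta_l\,e_{l,j}\sin(l\cdot x),\qquad c_d=\tfrac d{d-1}.$$
Then $\sum_i\sigma_i\otimes\sigma_i=2\mu I$. For $\nu\in(0,1]$ and independent $(\mathcal F_t)$-Brownian motions $B^i$, consider
$$d\rho+\operatorname{div}(u\rho)\,dt=(\nu+\mu)\Delta\rho\,dt+\sum_i\sigma_i\cdot\nabla\rho\,dB^i.\tag{1}$$
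This is the Itô form of the equation with viscosity $\nu$ and Stratonovich transport noise.

A *drift* $u$ is a progressively measurable, divergence-free, mean-zero field with $\|u_t\|$ bounded by a constant. A *solution* is an adapted process satisfying (1) in $H^{-1}$, with paths in $C([0,\infty);L^2)\cap L^2_{\rm loc}H^1$ and with $u\rho\in L^2_{\rm loc}L^2$. All initial data have zero spatial mean. The dissipation is
$$D_\nu(t)=2\nu\,\mathbb E\int_0^t\|\nabla\rho_{t'}\|^2dt'=\|\rho_0\|^2-\mathbb E\|\rho_t\|^2 .$$
*Anomalous dissipation at time $t$* means $\liminf_{\nu\downarrow0}D_\nu(t)>0$.

The 2D Navier–Stokes equations in vorticity form (NS) are the case $d=2$, $u=\nabla^\perp\Delta^{-1}\rho$. They are globally well posed (see [1, §2.3]), and $\|\nabla u_t\|=\|\rho_t\|\le\|\rho_0\|$. Up to a rescaling of the torus, (NS) and the case $u=0$ are the models in [1, Theorems 1.1 and 1.2].

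### Previous results

Agresti [1] proved the following for these two models. For each ball of $H^\delta$, $\delta>0$, there is a family $\theta^\nu$ such that $\liminf_\nu D_\nu(1)\ge(1-e^{-c\mu})\|\rho_0\|^2$ on that ball. The family comes from a compactness argument and is not explicit. In [1, §1.2] he conjectured that, for (NS), anomalous dissipation holds if and only if the noise lives at frequencies $\asymp\nu^{-\delta}$ with $\delta\ge1/2$. For passive scalars he conjectured that any $\delta>0$ suffices.

For noise independent of $\nu$, the main example is the Kraichnan spectrum $\theta_l^2\asymp|l|^{-d-2\alpha}$.

* Without drift, anomalous dissipation for $\alpha\in(0,1)$ is proved by Rowan [17, 18] on the torus and by Drivas, Galeati and Pappalettera [6] on $\mathbb R^d$. The sufficient conditions in [18] also allow anisotropic spectra, which we do not treat.
* For (NS) on $\mathbb R^2$, Galeati, Luongo and Pappalettera [9] prove anomalous dissipation of enstrophy for $\alpha<1/2$. For the surface quasi-geostrophic (SQG) and incompressible porous media (IPM) equations they prove anomalous regularization.
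* On $\mathbb T^2$, Luo and Tang [14] prove anomalous regularity and dissipation estimates for $u=\nabla^\perp(-\Delta)^{-(1+\beta)/2}\rho$, $0<\beta\le1$, when $\alpha<\beta/2$. For (NS) this is again $\alpha<1/2$.

### New results

Define
$$\Lambda_0(r)=\mu\sum_l\theta_l^2\min(|l|,r)^2,\qquad \Lambda(r)=\nu r^2+\Lambda_0(r),\qquad T(N)=\int_N^\infty\frac{dr}{r\Lambda(r)}.$$
The function $\Lambda$ is increasing and $\Lambda(r)/r^2$ is nonincreasing. For a family $(\theta^\nu)$, write $T_\nu$ for $T$ and set
$$\tau_-=\lim_{N\to\infty}\liminf_{\nu\downarrow0}T_\nu(N),\qquad \tau_+=\lim_{N\to\infty}\limsup_{\nu\downarrow0}T_\nu(N).$$
These numbers lie in $[0,\infty]$. The viscosity may also be restricted to any sequence tending to zero.

**Theorem 1.** *There is $c_0=c_0(d)>0$ with the following property. Let $(\theta^\nu)$ be any admissible family, and let $u^\nu$ be drifts with $\|\nabla u^\nu_t\|\le K$ a.s. for a constant $K$. Let $\rho^\nu$ solve (1) with a common deterministic datum $\rho_0\in L^2\setminus\{0\}$. This includes (NS).*

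*(a) If $t<\tau_-/6$, then $D_\nu(t)\to0$. If $t<\tau_+/6$, then $\liminf_\nu D_\nu(t)=0$.*

*(b) If $t>\tau_+/c_0$, then $\liminf_\nu D_\nu(t)>0$. If $\tau_+<\infty$, then $\lim_{t\to\infty}\liminf_\nu D_\nu(t)=\|\rho_0\|^2$.*

*(c) If $t>\tau_+/c_0$ and $\theta^\nu_l\to0$ for each $l$, then*
$$\liminf_\nu D_\nu(t)\ge\big(1-e^{-2\mu(t-\tau_+/c_0)}\big)\|\rho_0\|^2 .$$

*In particular, anomalous dissipation occurs at some time if and only if $\tau_+<\infty$. It occurs at every positive time if and only if $\tau_+=0$.*

The rate $2\mu$ in (c) is optimal: for $u=0$ and $\rho_0=\cos x_1$ we have $\mathbb E\rho_t=e^{-(\nu+\mu)t}\rho_0$.

**Corollary 2 (fixed noise).** *In Theorem 1, let $\theta$ be independent of $\nu$, and put $I=\int_1^\infty\frac{dr}{r\Lambda_0(r)}$.*

*(i) If $I=\infty$, then $D_\nu(t)\to0$ for every $t$.*

*(ii) If $I<\infty$, then*
$$\inf_{0<\nu\le1}D_\nu(t)>0\ \text{ for every }t>0,\qquad \lim_{t\to\infty}\sup_{0<\nu\le1}\mathbb E\|\rho^\nu_t\|^2=0.\tag{2}$$
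*For (NS) with $\rho_0\in L^\infty$, moreover, $\mathbb E\|\rho_t^\nu\|^2\le Ce^{-ct}\|\rho_0\|^2$, where $C,c>0$ depend only on $\mu,\theta,\|\rho_0\|_\infty$.*

For Kraichnan noise $\Lambda_0(r)\asymp r^{2-2\alpha}$, so (ii) applies for **every** $\alpha\in(0,1)$. Now take $\theta_l^2\asymp|l|^{-d-2}\log^\gamma(2+|l|)$, which is the energy spectrum $k^{-3}\log^\gamma k$. For $\gamma>-1$ we have $\Lambda_0(r)\asymp\log^{1+\gamma}r$ at infinity. Hence anomalous dissipation occurs exactly when $\gamma>0$. These noises are $C^\alpha$ in space for all $\alpha<1$.

**Corollary 3 (shell noise).** *In Theorem 1, suppose $\theta^\nu$ is supported in $\{M_\nu\le|l|\le2M_\nu\}$, with $M_\nu\ge1$. Anomalous dissipation occurs at some time if and only if $\liminf_\nu M_\nu/\sqrt{\log(1/\nu)}>0$. It occurs at every positive time if and only if $M_\nu/\sqrt{\log(1/\nu)}\to\infty$, and then*
$$\liminf_\nu D_\nu(t)\ge(1-e^{-2\mu t})\|\rho_0\|^2 .$$

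This gives the two main theorems of [1] with explicit noises that work for all $L^2$ data at once. The choice $M_\nu=\nu^{-\delta}$ proves the conjecture of [1] for passive scalars. For (NS), it proves the "if" part and refutes the "only if" part.

**Theorem 4 (rough drifts).** *Let $\theta$ be a fixed admissible sequence such that $|l|^{d+2\alpha}\theta_l^2$ has a positive finite limit as $|l|\to\infty$, where $\alpha\in(0,1)$. Let $\beta\in[0,1]$ satisfy $\beta>2\alpha-1$. Then (2) holds for solutions with any datum $\rho_0\in L^2\setminus\{0\}$ and any drifts satisfying $\|u^\nu_t\|_{\dot H^\beta}\le K$ a.s.*

This applies to SQG and IPM, where $\|u_t\|\le\|\rho_t\|$, for all $\alpha<1/2$ and all nonzero $L^2$ data. For the models of [14], it extends the range from $\alpha<\beta/2$ to $\alpha<(1+\beta)/2$.

### Method and credits

The proof has three ingredients.

1. We construct one Lyapunov function in frequency space that works for all admissible spectra.
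2. We use a frequency cut-off that reaches infinity in time comparable to $T(N)$. Averaging over its starting time makes the drift negligible.
3. A Girsanov shift by a fast shear moves energy out of the low modes, however large the drift is.

The equation for the mean spectrum is well known [7, 15, 18]. Negative power weights were used for isotropic noise on $\mathbb R^d$ in [3, 4, 8]. Lemma 8 is a version of the DiPerna–Lions commutator estimate [5] that is summable over scales, in the spirit of [2, 10, 16]. A splitting of the datum is also used in [9]. The condition $I<\infty$ corresponds to Feller's entrance test for the pair separation in the linear isotropic model; compare [12].

Unless stated otherwise, $c$ and $C$ denote positive constants depending only on $d$.

## 2. Preliminaries

In order to restart the equation, we allow $\mathcal F_0$-measurable data. Put $\|\rho\|_\Omega=(\mathbb E\|\rho\|^2)^{1/2}$. The following facts are standard.

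**Lemma 5.** *(i) Every solution satisfies $\|\rho_t\|^2+2\nu\int_0^t\|\nabla\rho\|^2=\|\rho_0\|^2$ a.s. Hence two solutions with the same drift satisfy*
$$\|\rho_t-\rho_t'\|\le\|\rho_0-\rho_0'\|\quad\text{a.s.}\tag{3}$$
*(ii) If $|\rho_0|\le b$ for a constant $b$, then a solution exists and $|\rho_t|\le b$.*

*Proof.* (i) Apply Itô's formula for the squared norm [13, Theorem 4.2.5], after localization. We have $\langle\sigma_i\cdot\nabla\rho,\rho\rangle=0$ and $\sum_i\|\sigma_i\cdot\nabla\rho\|^2=2\mu\|\nabla\rho\|^2$. The field $\max(-n,\min(\rho,n))\nabla\rho$ is the gradient of an $H^1$ function, so it is orthogonal to $u$. Dominated convergence gives $\langle u\rho,\nabla\rho\rangle=0$.

(ii) Mollify $u$ in space. The resulting coercive linear equation has a variational solution [13, Chapter 4]. Let $\Psi\ge0$ be smooth and convex, with $\Psi''$ bounded and zero set $[-b,b]$. Itô's formula [11] gives $d\int\Psi(\rho)=-\nu\int\Psi''(\rho)|\nabla\rho|^2dt$, so $|\rho|\le b$. By (i), the approximations are bounded in $L^2(\Omega\times(0,t);H^1)$. The mollified drifts converge strongly in $L^2$, so a weak limit satisfies (1) and the same bound. It has a continuous version by [13, Theorem 4.2.5]. ∎

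Let $\rho$ be a bounded solution, and let $P_l$ be the orthogonal projection onto $l^\perp$. For a bounded, real, even symbol $m$, define
$$p_k(t)=\mathbb E|\hat\rho_t(k)|^2,\qquad Q_m(t)=\sum_km(k)p_k(t),\qquad \Pi_m(u,\rho)=2\langle u\rho,\nabla m(D)\rho\rangle,$$
$$Lm(k)=2c_d\mu\sum_l\theta_l^2|P_lk|^2\big(m(k+l)-m(k)\big),\qquad \mathcal Lm=Lm-2\nu|k|^2m .$$
Terms with $P_lk=0$, including the term $l=-k$, are omitted. By symmetry, $c_d\sum_l\theta_l^2|P_lk|^2=|k|^2$.

The martingale part of $\hat\rho(k)$ has quadratic variation rate
$$\sum_i|k\cdot\widehat{\sigma_i\rho}(k)|^2=2c_d\mu\sum_l\theta_l^2|P_lk|^2|\hat\rho(k+l)|^2 .$$
The operator $L$ is symmetric, because $P_l(k+l)=P_lk$. So Itô's formula gives
$$\frac d{dt}Q_m=\sum_k(\partial_tm+\mathcal Lm)(k)\,p_k+\mathbb E\,\Pi_m(u_t,\rho_t).\tag{4}$$
Here $m$ may depend on $t$ in a Lipschitz way, uniformly in $k$. All series converge absolutely after integration in time, since $\mathbb E\int_0^t(\|\nabla\rho\|^2+\|u\rho\|^2)<\infty$.

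We write $m_N(k)=m(k/N)$.

## 3. A universal Lyapunov function and two barriers

**Lemma 6.** *There are $s\in(0,1)$, $c>0$ and an even function $w\in C^\infty(\mathbb R^d\setminus0)$, all depending only on $d$, with the following properties. The function $w$ is homogeneous of degree $-s$ and satisfies $(2|\xi|)^{-s}\le w(\xi)\le|\xi|^{-s}$. For every admissible $\theta$,*
$$Lw(k)\le-c\,\Lambda_0(|k|)\,w(k)\qquad(k\ne0).$$

*Proof.* Fix $k,l\in\mathbb R^d\setminus0$. In this proof, $\langle\cdot\rangle$ denotes the average over $l'$ in the orbit $\mathcal Gl$. Set
$$y=|P_{l'}k|^2,\qquad \mathcal AV=\big\langle y\,(V(k+l')-V(k))\big\rangle .$$
It suffices to prove $\mathcal Aw\le-c\min(|k|,|l|)^2w(k)$. By homogeneity we may take $|k|=1$. Put $r=|l|$. Then
$$0\le y\le\min(1,|k+l'|^2),\qquad\langle y\rangle=1-1/d.$$

*Step 1: the logarithm.* We have $|k+l'|^2|k-l'|^2=a+by$, where $a=(1-r^2)^2$ and $b=4r^2$. Pairing $l'$ with $-l'$ gives $\mathcal A\log|\cdot|=\frac14\langle\varphi(y)\rangle$, where $\varphi(y)=y\log(a+by)$. On $(0,1]$,
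$$\varphi''(y)=\frac b{a+by}+\frac{ab}{(a+by)^2}\ge\frac{4r^2}{(1+r^2)^2}.$$
Expanding around $\langle y\rangle$, we obtain
$$\mathcal A\log|\cdot|\ge\frac{1-1/d}4\log\Big(1+\big(2-\tfrac4d\big)r^2+r^4\Big)+\frac{r^2\operatorname{Var}(y)}{2(1+r^2)^2}.\tag{5}$$
If $d\ge3$, it follows that $V=\log|\cdot|$ satisfies
$$\mathcal AV\ge c\min(r^2,1).\tag{6}$$

*Step 2: an angular correction for $d=2$.* Let $\Theta(\xi)=\sin(4\arg\xi)$. Write $\vartheta=\arg k$, $\vartheta'=\arg l$ and $\Theta_k=\Theta(k)$. The arguments of the vectors $l'$ are $\pm\vartheta'+\frac\pi2\mathbb Z$, and $y=\sin^2(\vartheta-\arg l')$. Hence
$$\operatorname{Var}(y)=\tfrac18(1+\cos4\vartheta\cos4\vartheta')\ge\tfrac1{16}\Theta_k^2 .$$
By (5),
$$\mathcal A\log|\cdot|\ge cr^2(\Theta_k^2+r^2)\quad(r\le\tfrac12),\qquad \mathcal A\log|\cdot|\ge c\quad(r\ge\tfrac12).\tag{7}$$

Let $r\le\frac12$. Pairing $\pm l'$ gives $|\mathcal A\Theta|\le Cr^2$. Also $(\nabla\Theta(k)\cdot l')^2=16(1-\Theta_k^2)r^2y$, so Taylor's formula gives
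$$(\Theta(k+l')-\Theta_k)^2\ge8(1-\Theta_k^2)r^2y-Cr^4.$$
Since $\langle y^2\rangle\ge\frac14$,
$$\begin{aligned}\mathcal A(\Theta^2)&=2\Theta_k\,\mathcal A\Theta+\big\langle y(\Theta(k+l')-\Theta_k)^2\big\rangle\\&\ge r^2\big(2-2\Theta_k^2-C|\Theta_k|-Cr^2\big)\ \ge\ r^2-C'r^2(\Theta_k^2+r^2).\end{aligned}$$
For every $r$ we also have $|\mathcal A(\Theta^2)|\le1$. By (7), the function $V=\log|\cdot|+\varepsilon_*\Theta^2$ therefore satisfies (6) for a small absolute constant $\varepsilon_*\in(0,\frac12]$.

*Step 3: exponentiation.* Put $w=e^{-sV}$ and $Y=V(k+l')-V(k)$. Then $\big|Y-\log|k+l'|\big|\le\frac12$. For $s\le1$,
$$e^{-sY}-1\le-sY+s^2Y^2\max(1,e^{-Y}).$$
If $r\le10$, then $yY^2\max(1,e^{-Y})\le Cr^2$. For $r\le\frac12$ this follows from $|Y|\le Cr$, and otherwise from $y\le|k+l'|^2$. Thus (6) gives $\mathcal Aw\le-cs\,r^2w(k)$ for $r\le 10$, once $s$ is small.

If $r\ge10$, then $Y\ge1$, so $\mathcal Aw\le-\frac12(1-e^{-s})w(k)$. ∎

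Fix two smooth nondecreasing functions:

* $F$ is concave on $[0,\infty)$, with $F(y)=2y$ for $y\le\frac14$ and $F(y)=1$ for $y\ge\frac34$;
* $G$ is convex on $[0,1]$, with $G=0$ on $[0,1/e]$ and $G(1)=1$.

Define
$$f(\xi)=F(w(\xi)),\quad f(0)=1,\qquad g(\xi)=G(e^{-|\xi|^2}).$$
Both functions are smooth and even, take values in $[0,1]$, equal $1$ at the origin, and tend to $0$ at infinity.

**Lemma 7.** *The functions $N\partial_Nf_N$ and $N\partial_Ng_N$ are nonnegative and uniformly bounded. There is $c_0=c_0(d)>0$ such that, for all $N>0$,*
$$\mathcal Lf_N\le-c_0\Lambda(N)\,N\partial_Nf_N,\qquad \mathcal Lg_N\ge-6\Lambda(N)\,N\partial_Ng_N .\tag{8}$$

*Proof.* At $k=0$ all terms vanish. For $k\neq 0$ we have $N\partial_Nf_N=sF'(w_N)w_N$. Concavity gives $Lf_N\le F'(w_N)Lw_N$ and $F(w_N)\ge F'(w_N)w_N$. By Lemma 6,
$$\mathcal Lf_N(k)\le-c\Lambda(|k|)F'(w_N)w_N .$$
Where $F'(w_N)\ne0$ we have $|k|\ge N/2$, so $\Lambda(|k|)\ge\Lambda(N)/4$. This proves the first inequality.

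Let $\gamma(\xi)=e^{-|\xi|^2}$. Since $\nabla^2\gamma\ge-2I$ and $0\le\gamma\le1$,
$$\tfrac12\big(\gamma(\xi+\eta)+\gamma(\xi-\eta)\big)-\gamma(\xi)\ge-\min(|\eta|^2,1).$$
Hence $L\gamma_N\ge-4|k/N|^2\Lambda_0(N)$. Convexity gives $Lg_N\ge G'(\gamma_N)L\gamma_N$ and $G\le G'$. Therefore
$$\mathcal Lg_N\ge-4\Lambda(N)|k/N|^2G'(\gamma_N).$$
Finally, $N\partial_Ng_N=2|k/N|^2\gamma_NG'(\gamma_N)\ge\frac2e|k/N|^2G'(\gamma_N)$, and $2e<6$. ∎

## 4. The flux of the drift

**Lemma 8.** *Let $m\in\{f,g\}$, let $u\in H^1$ be divergence-free, and let $\rho\in H^1\cap L^\infty$. Then*
$$\sup_{N>0}|\Pi_{m_N}(u,\rho)|+\Big(\int_0^\infty|\Pi_{m_N}(u,\rho)|^2\frac{dN}N\Big)^{1/2}\le C\|\nabla u\|\,\|\rho\|_\infty\|\rho\| .$$

*Proof.* First let $\psi$ be smooth, real and even, constant on $|\xi|\le1$, and zero on $|\xi|\ge4$. Write $u=u^{\rm lo}+u^{\rm hi}$, where $u^{\rm lo}$ contains the modes $|k|\le N/4$. Directly from the definition,
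$$|\Pi_{\psi_N}(u^{\rm hi},\rho)|\le8N\|\psi\|_\infty\|u^{\rm hi}\|\,\|\rho\|_\infty\|\rho\| .$$

By antisymmetry, $\Pi_{\psi_N}(u^{\rm lo},\rho)=-\langle\mathcal C\rho,\rho\rangle$, where $\mathcal C=[\psi_N(D),u^{\rm lo}\cdot\nabla]$. The matrix entry of $\mathcal C$ between frequencies $j$ and $k$ vanishes unless $|j-k|\le N/4$ and $\psi_N(j)\ne\psi_N(k)$. These conditions force $|j|,|k|\in[N/2,5N]$. We may therefore replace $\rho$ by $\rho^{(N)}=\phi(D/N)\rho$, where $\phi\in C_c^\infty(\mathbb R^d\setminus0)$ is a fixed radial function equal to $1$ on $\frac12\le|\xi|\le5$.

Let $\kappa$ be the convolution kernel of $\psi(D)$ on $\mathbb R^d$. Then
$$\mathcal C\varphi(x)=\int_{\mathbb R^d}N^{d+1}(\nabla\kappa)(Nz)\cdot\big(u^{\rm lo}(x-z)-u^{\rm lo}(x)\big)\varphi(x-z)\,dz .$$
We have $\int|z||\nabla\kappa|\,dz\le C\|\psi\|_{C^{d+2}}$ and $\|\rho^{(N)}\|_\infty\le C\|\rho\|_\infty$. Altogether,
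$$|\Pi_{\psi_N}(u,\rho)|\le C\|\psi\|_{C^{d+2}}\|\rho\|_\infty\Big(N\|u^{\rm hi}\|\,\|\rho\|+\|\nabla u^{\rm lo}\|\,\|\rho^{(N)}\|\Big).\tag{9}$$
By Parseval, $N\|u^{\rm hi}\|\le4\|\nabla u\|$ and
$$\int_0^\infty N^2\|u^{\rm hi}\|^2\frac{dN}N=8\|\nabla u\|^2,\qquad\int_0^\infty\|\rho^{(N)}\|^2\frac{dN}N\le C\|\rho\|^2 .$$
So the estimate of the lemma holds for $\psi$, with constant $C\|\psi\|_{C^{d+2}}$.

Now let $\chi$ be smooth and radial, equal to $1$ on $|\xi|\le1$ and to $0$ on $|\xi|\ge2$. Then
$$m_N=\chi_N+\sum_{n\in\mathbb Z}(\psi^n)_{2^nN},\qquad\psi^n(\xi)=(m-\chi)(2^n\xi)\,\big(\chi(\xi/2)-\chi(\xi)\big).\tag{10}$$
The function $m-\chi$ is smooth and vanishes at $0$. Near infinity it is either zero or homogeneous of degree $-s$. Hence $\|\psi^n\|_{C^{d+2}}\le C2^{-s|n|}$.

The series (10) converges pointwise and boundedly, so it converges in $H^1$ when applied to $\rho$. Both norms in the lemma are invariant under dilations of $N$. Summing over $n$ completes the proof. ∎

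## 5. Moving cut-offs

In Sections 5 and 6 we assume $\|\nabla u_t\|\le U$ for all $t$, where $U$ is a bounded $\mathcal F_0$-measurable random variable. For a bounded datum, put
$$\Gamma=\Gamma(\rho_0)=\|\rho_0\|_{L^\infty(\Omega\times\mathbb T^d)}\,\mathbb E\big[U\|\rho_0\|\big],\qquad\Phi_m(t,N)=\mathbb E\,\Pi_{m_N}(u_t,\rho_t).$$
For $m\in\{f,g\}$ and a.e. $t$, Lemmas 5 and 8 give
$$\sup_N|\Phi_m(t,N)|+\|\Phi_m(t,\cdot)\|_{L^2(dN/N)}\le C\Gamma.\tag{11}$$
Suppose $n$ is a positive $C^1$ function with $n'/n\ge A>0$ on an interval $J$ of length at most $\delta$. Cauchy–Schwarz and the substitution $N=n(a)$ give
$$\frac1\delta\int_J|\Phi_m(t,n(a))|\,da\le\frac{C\Gamma}{\sqrt{A\delta}}.\tag{12}$$

The next result says that energy above a high frequency is dissipated within a time comparable to $T$.

**Proposition 9.** *Given $\varepsilon,h,\tau>0$ and $N_0\ge1$, there is $N_1=N_1(d,\varepsilon,h,\tau,N_0)$ with the following property. If $T(N_0)\le\tau$, then every bounded solution satisfies*
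$$\mathbb E\|\rho_{t_1+h+\tau/c_0}\|^2\le Q_{f_{N_1}}(t_1)+\varepsilon\Gamma\qquad\text{for all }t_1\ge0.\tag{13}$$

*Proof.* Let $N_1>N_0$ and $\delta\in(0,h]$. The solution of
$$n'=c_0n\Lambda(n),\qquad n(0)=N_1,$$
blows up at time $S=T(N_1)/c_0\le\tau/c_0$. For $a\in[0,\delta]$, set $N(t)=N_1$ on $[t_1,t_1+a]$ and $N(t)=n(t-t_1-a)$ afterwards. By (8), $(\partial_t+\mathcal L)f_{N(t)}\le0$.

Integrate (4) from $t_1$ to $t$, and let $t\uparrow t_1+a+S$. Then $f_{N(t)}\to1$ boundedly, and $(p_k(t))_k$ is continuous in $\ell^1$. Using (11) on $[t_1,t_1+a]$, we obtain
$$\mathbb E\|\rho_{t_1+a+S}\|^2\le Q_{f_{N_1}}(t_1)+C\Gamma\delta+\int_{t_1+a}^{t_1+a+S}|\Phi_f(t,n(t-t_1-a))|\,dt .$$
The left side is at least the left side of (13).

Average over $a\in[0,\delta]$ and exchange the integrals. For each $t\in[t_1,t_1+\delta+S]$, apply (12) with $A=c_0\Lambda(N_1)$. The total error is at most
$$C\Gamma\Big(\delta+\frac{h+\tau/c_0}{\sqrt{\delta\Lambda(N_1)}}\Big).$$
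Since $\Lambda$ is increasing, $\tau\ge T(N_0)\ge\log(N_1/N_0)/\Lambda(N_1)$. Choosing first $\delta$ small and then $N_1$ large makes the error at most $\varepsilon\Gamma$. ∎

This proof uses the equation and (11) only on $[t_1,\infty)$.

**Proof of Theorem 1(a).** By (3) and Lemma 5(ii), we may assume that $\rho_0$ is bounded. The drifts are kept unchanged in this approximation. Take $U=K$.

Choose $\delta>0$ with $6(t+\delta)<\tau_-$. Fix $A,N_0\ge1$ and solve
$$n'=6n\max(\Lambda(n),A),\qquad n(0)=N_0.$$
We claim that the blow-up time $S$ exceeds $t+\delta$ for all small $\nu$. Put $N_1=N_0e^{6A(t+2\delta)}$. If $\Lambda(N_1)\le A$, then $S\ge t+2\delta$. Otherwise $S\ge T_\nu(N_1)/6$. Since $\liminf_\nu T_\nu(N_1)\ge\tau_-$, the claim follows.

For $a\in[0,\delta]$, apply (4) to the symbol $g_{n(t'+a)}$ on $0\le t'\le t$. By (8),
$$\mathbb E\|\rho_t\|^2\ge Q_{g_{n(t+a)}}(t)\ge Q_{g_{N_0}}(0)-\int_0^t|\Phi_g(t',n(t'+a))|\,dt'.$$
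Averaging over $a$ and using (12), we get
$$\liminf_\nu\mathbb E\|\rho^\nu_t\|^2\ge Q_{g_{N_0}}(0)-Ct\Gamma/\sqrt{A\delta}.$$
Letting $A\to\infty$ and $N_0\to\infty$ gives $D_\nu(t)\to0$.

If $6t<\tau'<\tau_+$, choose $\nu_j\to0$ with $T_{\nu_j}(j)\ge\tau'$. Along this sequence $\tau_-\ge\tau'$, so $D_{\nu_j}(t)\to0$. ∎

## 6. Leaving the low frequencies

To use (13), we must make $Q_{f_{N_1}}$ smaller than the initial energy. There are two cases, according to where the noise is concentrated.

**Lemma 10 (high-frequency noise).** *Given $\varepsilon>0$ and $N_1$, there is $R=R(d,\mu,\varepsilon,N_1)$ with the following property. If $\sum_{|l|\le R}\theta_l^2\le\varepsilon$, then every bounded solution satisfies*
$$Q_{f_{N_1}}(t)\le(e^{-2\mu t}+4\varepsilon)\|\rho_0\|_\Omega^2+\varepsilon\Gamma\qquad(t\ge0).$$

*Proof.* Let $m=A^{-1}\int_{N_1}^{e^AN_1}f_N\,\frac{dN}N$. Then $f_{N_1}\le m\le1$ and $\mathcal Lm\le0$. By (11), we can fix $A$ so large that $|\mathbb E\Pi_m|\le C\Gamma A^{-1/2}\le2\mu\varepsilon\Gamma$. Choose $R$ such that $m(k)\le\varepsilon$ for $|k|\ge R/2$.

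We claim that $\mathcal Lm\le-2\mu(m-4\varepsilon)$ for $k\ne0$. This is clear if $m(k)\le4\varepsilon$. Otherwise $|k|<R/2$, so $\sum_l\theta_l^2m(k+l)\le2\varepsilon$. Then
$$Lm(k)\le-2\mu|k|^2m(k)+8\mu\varepsilon|k|^2\le-2\mu(m(k)-4\varepsilon).$$
Since the zero mode vanishes, (4) gives
$$Q_m'\le-2\mu Q_m+8\mu\varepsilon\|\rho_0\|_\Omega^2+2\mu\varepsilon\Gamma.$$
Integrating proves the lemma. ∎

**Lemma 11 (a low mode is present).** *Given $\varepsilon,h\in(0,1]$ and $N_1,R,K$, there is $Z_0<\infty$, depending only on these numbers and on $d,\mu$, with the following property. Suppose $\sum_{|l|\le R}\theta_l^2>\varepsilon$ and $\|u_t\|\le K$, and let $\rho$ be a bounded solution. Then there are $t_1\in(0,h]$ and a probability $\tilde{\mathbb P}=Z\,\mathbb P$ such that:*

* *$Z>0$ is $\mathcal F_{t_1}$-measurable and independent of $\mathcal F_0$, and $\mathbb EZ^2\le Z_0$;*
* *$\sum_kf_{N_1}(k)\,\tilde{\mathbb E}|\hat\rho_{t_1}(k)|^2\le(1-\frac1d+3\varepsilon)\|\rho_0\|_\Omega^2$.*

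*Proof.* Normalize $\|\rho_0\|_\Omega=1$.

*Choice of the shear.* Some orbit in $\{|l|\le R\}$ has $\theta_l^2\ge\varepsilon(2R+1)^{-d}$. It contains two non-parallel vectors, so the associated vectors $e_{l,j}$ contain a basis of $\mathbb R^d$. No $k\ne0$ is orthogonal to this whole basis. Hence one of its elements $e=e_{l,j}$ satisfies
$$\sum_{k\cdot e=0}p_k(0)\le1-\frac1d .$$
Put $v(x)=e\cos(l\cdot x)$. One of the noise fields is $\sigma_{i_0}=\lambda v$, with $\lambda^2\ge4\mu\varepsilon(2R+1)^{-d}$. There are only finitely many possible $v$, so all constants below can be taken uniform in $v$.

*Choice of the amplitude.* Let $\mathcal K\subset\mathbb Z^d$ be a finite set outside which $f_{N_1}\le\varepsilon$. Define
$$\varphi_{k,A}(x)=\exp\big(ik\cdot(x+Av(x))\big).$$
If $k\cdot e=0$, this equals $\exp(ik\cdot x)$. Otherwise $\langle\varphi_{k,A},\varphi_{k,A'}\rangle=J_0((A-A')k\cdot e)$, where the Bessel function $J_0$ tends to zero at infinity.

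Fix an integer $n\ge2|\mathcal K|/\varepsilon$. Choose $A_*$ so large that, for each $k\in\mathcal K$ with $k\cdot e\ne0$, the Gram matrix of $(\varphi_{k,jA_*})_{j=1}^n$ has norm at most $2$. For these $k$,
$$\sum_{j=1}^n|\langle\rho_0,\varphi_{k,jA_*}\rangle|^2\le2\|\rho_0\|^2 .$$
Sum over these $k$, take expectations, and pick the best $j$. We obtain a deterministic $A\in[A_*,nA_*]$ with
$$\sum_{k\in\mathcal K}\mathbb E|\langle\rho_0,\varphi_{k,A}\rangle|^2\le1-\frac1d+\varepsilon.\tag{14}$$

*Change of measure.* For $t_1\in(0,h]$, put $z=A/(\lambda t_1)$ and $Z=\exp(-zB^{i_0}_{t_1}-z^2t_1/2)$. By Girsanov's theorem, $\tilde B^i_t=B^i_t+\delta_{ii_0}z\min(t,t_1)$ are independent Brownian motions under $\tilde{\mathbb P}$. On $[0,t_1]$, the process $\rho$ solves (1) with noise $\tilde B$ and drift $u+(A/t_1)v$.

Let $\varphi_t=\varphi_{k,A(1-t/t_1)}$. Since $v\cdot\nabla v=0$, we have $\partial_t\varphi_t+(A/t_1)v\cdot\nabla\varphi_t=0$. Testing the equation against $\varphi_t$ gives
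$$\hat\rho_{t_1}(k)-\langle\rho_0,\varphi_{k,A}\rangle=\int_0^{t_1}\langle\rho,u\cdot\nabla\varphi+(\nu+\mu)\Delta\varphi\rangle\,dt-\sum_i\int_0^{t_1}\langle\rho,\sigma_i\cdot\nabla\varphi\rangle\,d\tilde B^i .$$
The spatial $C^2$ norm of $\varphi_t$ is bounded independently of $t_1$. Also $\|\rho_t\|\le\|\rho_0\|$ a.s., and $\tilde{\mathbb P}=\mathbb P$ on $\mathcal F_0$. So the right side has $L^2(\tilde{\mathbb P})$ norm at most $C'\sqrt{t_1}$, where $C'$ depends only on the parameters in the statement.

By (14), a small $t_1$ depending only on these parameters gives
$$\sum_{k\in\mathcal K}\tilde{\mathbb E}|\hat\rho_{t_1}(k)|^2\le1-\frac1d+2\varepsilon.$$
The modes outside $\mathcal K$ contribute at most $\varepsilon$ to the weighted sum. Finally, $\mathbb EZ^2=\exp(A^2/(\lambda^2t_1))$ is bounded in terms of the same parameters. ∎

**Proposition 12 (contraction).** *For $h\in(0,1]$ there is $\varepsilon_0=\varepsilon_0(d,\mu,h)>0$ with the following property. For all $\tau,N_0,K$ there is $\eta=\eta(d,\mu,h,\tau,N_0,K)>0$ such that every solution satisfies*
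$$\mathbb E\|\rho_{t_*}\|^2\le(1-\eta)\,\mathbb E\|\rho_0\|^2,\qquad t_*=2h+\tau/c_0,$$
*provided $T(N_0)\le\tau$, $U\le K$, and there is a bounded datum $\rho_0^\flat$ with*
$$\|\rho_0-\rho_0^\flat\|_\Omega\le\varepsilon_0\|\rho_0\|_\Omega,\qquad\Gamma(\rho_0^\flat)\le K\|\rho_0\|_\Omega^2 .$$

*Proof.* With the drift fixed, the equation is linear, so normalize $\|\rho_0\|_\Omega=1$. Let $q=\max(e^{-2\mu h},1-1/d)$. Choose $\varepsilon_0$ with $\sqrt q\,(1+\varepsilon_0)+\varepsilon_0<1$. Then choose $\varepsilon,\eta_0\in(0,1)$ with
$$\big((q+4\varepsilon)(1+\varepsilon_0)^2+2\varepsilon K\big)^{1/2}+\varepsilon_0\le(1-\eta_0)^{1/2}.$$
Take $N_1$ from Proposition 9 and $R$ from Lemma 10. Let $\rho^\flat$ be the solution with datum $\rho_0^\flat$ and the same drift.

If $\sum_{|l|\le R}\theta_l^2\le\varepsilon$, apply Lemma 10 to $\rho^\flat$, and set $t_1=h$ and $Z=1$. Otherwise apply Lemma 11 to $\rho^\flat$, noting that $\|u_t\|\le\|\nabla u_t\|\le K$. In both cases, with $\tilde{\mathbb P}=Z\,\mathbb P$,
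$$\sum_kf_{N_1}(k)\,\tilde{\mathbb E}|\hat\rho^\flat_{t_1}(k)|^2\le(q+4\varepsilon)(1+\varepsilon_0)^2+\varepsilon K .$$

Under $\tilde{\mathbb P}$, the increments of the $B^i$ after time $t_1$ are still Brownian. Estimate (11) holds with the same $\Gamma$, because it comes from a pathwise $\mathcal F_0$-measurable bound. So Proposition 9 applies under $\tilde{\mathbb P}$. Together with (3) and the monotonicity of the norm, it gives $\tilde{\mathbb E}\|\rho_{t_*}\|^2\le1-\eta_0$.

Let $X=\|\rho_0\|^2-\|\rho_{t_*}\|^2$, so that $0\le X\le\|\rho_0\|^2$. Since $Z$ is independent of $\mathcal F_0$,
$$\eta_0^2\le(\mathbb E[ZX])^2\le\mathbb E\big[Z^2\|\rho_0\|^2\big]\,\mathbb EX\le Z_0\,\mathbb EX .$$
Take $\eta=\eta_0^2/Z_0$. ∎

## 7. Proofs of Theorem 1(b), (c) and the corollaries

Let $t>\tau_+/c_0$. Choose $\tau>\tau_+$ and $h\in(0,1]$ with $t_*=2h+\tau/c_0\le t$. There are $N_0$ and $\nu_0$ such that $T_\nu(N_0)\le\tau$ for all $\nu\le\nu_0$. Take $U=K$.

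**Theorem 1(b).** Choose a bounded deterministic $\rho_0^\flat$ with $\|\rho_0-\rho_0^\flat\|\le\varepsilon_0\|\rho_0\|$. Proposition 12, applied with a sufficiently large constant in place of $K$, gives $D_\nu(t)\ge\eta\|\rho_0\|^2$ for all $\nu\le\nu_0$.

For the second assertion, fix $\varepsilon>0$. Choose $\rho_0^\flat$ with $\|\rho_0-\rho_0^\flat\|\le\varepsilon$ and $b=\|\rho_0^\flat\|_\infty<\infty$. Restart $\rho^\flat$ at the times $jt_*$. As long as $\|\rho^\flat_{jt_*}\|_\Omega\ge\varepsilon$, we have
$$\Gamma(\rho^\flat_{jt_*})\le(bK/\varepsilon)\|\rho^\flat_{jt_*}\|_\Omega^2 .$$
Proposition 12 then contracts the energy of $\rho^\flat$ by a factor independent of $j$ and of $\nu\le\nu_0$. After a number of steps independent of $\nu$, we reach $\|\rho^\flat\|_\Omega\le\varepsilon$. From then on $\|\rho\|_\Omega\le2\varepsilon$, by (3). ∎

**Theorem 1(c).** By (3) we may assume that $\rho_0$ is bounded. Given $\varepsilon$, take $N_1$ from Proposition 9 and $R$ from Lemma 10. The hypothesis of Lemma 10 holds for small $\nu$. With $t_1=t-h-\tau/c_0$, we obtain
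$$\limsup_\nu\mathbb E\|\rho^\nu_t\|^2\le(e^{-2\mu t_1}+4\varepsilon)\|\rho_0\|^2+2\varepsilon\Gamma .$$
Let $\varepsilon\to0$, $h\to0$ and $\tau\downarrow\tau_+$. ∎

**Corollary 2.** As $\nu\downarrow0$, $T_\nu(N)$ increases to $\int_N^\infty dr/(r\Lambda_0(r))$. If $I=\infty$, then $\tau_-=\infty$, and Theorem 1(a) gives (i). If $I<\infty$, then $\tau_+=0$ and we may take $\nu_0=1$ above. This gives (2).

For (NS) with bounded datum, restart at time $jt_*$ with $U=\|\rho_{jt_*}\|$ and $\rho^\flat=\rho$. By Lemma 5, $U\le\|\rho_0\|_\infty$ and $\Gamma\le\|\rho_0\|_\infty\|\rho_{jt_*}\|_\Omega^2$. So Proposition 12 applies at every step with $K=\|\rho_0\|_\infty$. This gives exponential decay. ∎

**Corollary 3.** Write $M=M_\nu$. Then $\mu\min(r,M)^2\le\Lambda_0(r)\le4\mu M^2$. Using
$$\int_N^\infty\frac{dr}{r(\nu r^2+a)}=\frac1{2a}\log\Big(1+\frac a{\nu N^2}\Big),$$
we get
$$\frac{\log(1+\mu/(\nu N^2))}{8\mu M^2}\le T_\nu(N)\le\frac1{2\mu N^2}+\frac{\log(1+\mu/\nu)}{2\mu M^2}.$$
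Thus $\ell/8\le\tau_+\le\ell/2$, where $\ell=\limsup_\nu\log(1/\nu)/(\mu M_\nu^2)$. Now apply Theorem 1. Part (c) applies when $\ell=0$, because then $M_\nu\to\infty$. ∎

## 8. Proof of Theorem 4

In this section, constants may also depend on $\mu,\theta,\alpha,\beta$. For rough drifts we need a barrier with faster decay, so we now take $w(\xi)=|\xi|^{-d}$.

*Step 1: $Lw(k)\le-c|k|^{2-2\alpha}w(k)$ for large $|k|$.* Put $\omega=k/|k|$. Pairing $\pm l$ gives
$$\frac{Lw(k)}{|k|^{2-2\alpha}w(k)}=\frac{2c_d\mu}{|k|^d}\sum_{l\ne0,\pm k}|l|^{d+2\alpha}\theta_l^2\,H_\omega\Big(\frac l{|k|}\Big),\tag{15}$$
where
$$H_\omega(\xi)=\frac{|P_\xi\omega|^2}{|\xi|^{d+2\alpha}}\Big(\frac{|\omega+\xi|^{-d}+|\omega-\xi|^{-d}}2-1\Big).$$
We have $|H_\omega|\le C|\xi|^{2-d-2\alpha}$ near $0$ and $|H_\omega|\le C|\xi|^{-d-2\alpha}$ near infinity. Near $\pm\omega$ we have $|H_\omega|\le C|\xi\mp\omega|^{2-d}$, because $|P_\xi\omega|\le|\xi\mp\omega|$.

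The points $0,\pm\omega$ belong to the lattice $\mathbb Z^d/|k|$ and are omitted from the sum. Their $\varepsilon$-neighbourhoods and the region $|\xi|>1/\varepsilon$ therefore contribute $O(\varepsilon^{2-2\alpha}+\varepsilon^{2\alpha})$ to both (15) and $\int H_\omega$, uniformly in $k$. On the remaining region, the Riemann sums converge uniformly in $\omega$. Hence (15) converges, as $|k|\to\infty$, to a positive multiple of $\int H_\omega$. This integral does not depend on $\omega$.

To compute it, note that the harmonic extension of $\zeta\mapsto1-(\omega\cdot\zeta)^2$ from the unit sphere to the ball is
$$1-\tfrac1d-(\omega\cdot x)^2+\tfrac1d|x|^2.$$
At $x=-r\omega$, with $r<1$, it equals $(1-\frac1d)(1-r^2)$. Since $|\omega+r\zeta|=|r\omega+\zeta|$, Poisson's formula shows that the mean of $|P_\xi\omega|^2|\omega+\xi|^{-d}$ over $|\xi|=r$ is $1-\frac1d$ for $r<1$. For $r>1$ it is $(1-\frac1d)r^{-d}$, because $|\omega+r\zeta|=r|\omega/r+\zeta|$. Therefore
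$$\int H_\omega=|\mathbb S^{d-1}|\Big(1-\frac1d\Big)\int_1^\infty(r^{-d}-1)\frac{dr}{r^{1+2\alpha}}<0 .$$

*Step 2: the barrier and the flux.* Let $f=F(w)$. Where $F'(w_N)\neq0$, we have $|k|\ge N$. For large $N$, Step 1 and the concavity of $F$ therefore give
$$\mathcal Lf_N\le F'(w_N)Lw_N\le-c_1N^{2-2\alpha}\,N\partial_Nf_N .$$

Let $U$ now bound $\|u_t\|_{\dot H^\beta}$, and define $\Gamma$ with this $U$. Estimate (9) requires only $u\in L^2$, and
$$N\|u^{\rm hi}\|+\|\nabla u^{\rm lo}\|\le CN^{1-\beta}\|u\|_{\dot H^\beta}.$$
In (10) we now have $\psi^n=0$ for $n\le-2$, and $\|\psi^n\|_{C^{d+2}}\le C2^{-dn}$ otherwise. Since $d>1-\beta$, summation gives $|\Phi_f(t,N)|\le C\Gamma N^{1-\beta}$.

*Step 3: conclusion.* For large $N_1$, solve $n'=c_1n^{3-2\alpha}$ with $n(0)=N_1$. The blow-up time is $S=CN_1^{2\alpha-2}$. Apply (4) to $f_{n(t-t_1)}$ and let $t\uparrow t_1+S$. This gives
$$\mathbb E\|\rho_{t_1+S}\|^2\le Q_{f_{N_1}}(t_1)+C\Gamma\int_0^Sn(a)^{1-\beta}da\le Q_{f_{N_1}}(t_1)+C\Gamma N_1^{2\alpha-1-\beta},$$
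where we used $\beta>2\alpha-1$. Thus, for any $\varepsilon,h>0$, estimate (13) holds with $\tau=0$ and some $N_1$ independent of $\nu$.

Since $\theta$ is fixed, for each $\varepsilon<1$ we can choose $R$ with $\sum_{|l|\le R}\theta_l^2>\varepsilon$. So Lemma 10 is not needed. Lemma 11 still applies: about $f$ it uses only that $0\le f\le1$ and $f\to0$ at infinity, and we have $\|u_t\|\le\|u_t\|_{\dot H^\beta}\le K$.

The proof of Proposition 12 now gives its conclusion with $t_*=2h$, for all $\nu\in(0,1]$. The proof of Theorem 1(b) uses only that conclusion and Lemma 5, so it yields (2). ∎
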